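\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\OO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\Hd}{\mathcal H_d({\bf c})}
\newcommand{\Cov}{Cov_d({\bf c})}
\newcommand{\tS}{\widetilde S}
\newcommand{\tA}{\widetilde A}
\newcommand{\tg}{\tilde\gamma}
\newcommand{\ta}{\tilde a}
\newcommand{\lev}{\operatorname{lev}}

\title{Random covers of the projective line and the components of Hurwitz curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider covers of $\PP^1$ of large degree with a fixed number $r\geq 4$ of branch points. We prove that almost all of them are determined up to deformation by their local monodromy classes and their lifting invariant. The same holds within every individual ramification profile that has few points over the branch locus. For $r=4$ this determines the large components of the 1-dimensional Hurwitz space. For instance, covers with four points of total ramification form sixteen large components in odd degree and two in even degree. We also compute the asymptotic slope of these components in the moduli space of curves.
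\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\Hd$ denote the Hurwitz space of connected degree $d$ covers of $\PP^1$ with $r$ ordered branch points and ramification profile ${\bf c}=(c_1,\ldots,c_r)$, where the $c_i$ are conjugacy classes of $S_d$. Its irreducible components are the orbits of the pure braid group on
$$\Cov=\{(\gamma_1,\ldots,\gamma_r)\ |\ \gamma_i\in c_i,\ \gamma_1\cdots\gamma_r=1,\ \langle\gamma_1,\ldots,\gamma_r\rangle \mbox{ transitive}\}/S_d .$$
The problem of describing these orbits goes back to Clebsch and Hurwitz, who showed that simply branched covers form one family. For a fixed group and many branch points, the orbits are classified by the conjugacy classes and a lifting invariant. This is the theorem of Conway--Parker and Fried--V\"olklein \cite{FV}, cf.\ \cite{W}. Dunfield and Thurston \cite{DT} treated the analogous case of a base of large genus. There are also complete answers for special profiles, such as 3-cycles \cite{F} and pure cycles in genus zero \cite{LO}.

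Four branch points is the opposite extreme. Here $\Hd$ is a curve, and there are only two braids to act on about $(d!)^2$ covers. Chen \cite{C} wrote down this action and expressed the slope of a component as a sum over its orbit, so his formula can be evaluated only when the orbit is known. The closest results on such orbits that we know of concern $SL_2$. They are Goldman's ergodicity theorem for $SU(2)$ \cite{G}, the giant orbit of Bourgain, Gamburd and Sarnak on Markoff surfaces modulo $p$ \cite{BGS}, and its analogue for the four-punctured sphere \cite{KN}.

In this paper, we show that the invariants of Conway--Parker classify almost all covers of large degree, already for four branch points. Let $\tS_d$ be the double cover of $S_d$ generated in the real Clifford algebra by the unit vectors $[ij]=({\bf e}_i-{\bf e}_j)/\sqrt2$, and let $\tA_d$ be the preimage of $A_d$. The group $S_d$ acts on $\tS_d$ by conjugation. Put $G=A_d$ if all the $c_i$ are even and $G=S_d$ otherwise. Two covers in $\Cov$ have the same \emph{type} if they are represented by tuples that lift to tuples in $\tS_d$ with product one and with $G$-conjugate corresponding entries. The type is constant on each component.

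\begin{theorem}
\label{every}
There is a constant $\kappa>0$ with the following property. Fix $r\geq4$ and $\epsilon>0$, and let $d$ be large. If each $c_i$ has at most $\kappa\log d$ cycles, then for every type in $\Cov$, a single component of $\Hd$ contains a proportion at least $1-\epsilon$ of the covers of that type.
\end{theorem}

A random permutation has about $\log d$ cycles, so typical profiles need a separate statement.

\begin{theorem}
\label{random}
Fix $r\geq 4$ and $\epsilon>0$. Choose uniformly a connected degree $d$ cover unramified outside $r$ given points. With probability tending to one as $d\to\infty$, its component contains a proportion at least $1-\epsilon$ of the covers with the same profile and type.
\end{theorem}

We call these the \emph{main components}. The bound $r\geq4$ is sharp, because covers with three branch points are rigid.

\begin{example}
\label{total}
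Let $r=4$ and let every $c_i$ be the class of $d$-cycles. We will see that there are $(2+o(1))(d!)^2/d^4$ covers, equidistributed among the types. For odd $d$, the lifts of $d$-cycles form four $A_d$-classes. Modulo even numbers of sign changes and odd relabelings, this gives $4^4/16=16$ types, hence sixteen main components. For even $d$, the lifts form two $S_d$-classes and there are $2^4/8=2$ main components. The cyclic covers in \cite[Example 1.3]{C} show that small components also occur.
\end{example}

\begin{corollary}
\label{slope}
Let $r=4$. In the setting of either theorem, a main component maps to a curve of slope $(6\pi^2+o(1))/g$ in $\overline{\mathcal M}_g$, where $g$ is the genus of the covers.
\end{corollary}

Let us outline the proof for $r=4$. Cutting $\PP^1$ along a loop around two branch points splits a cover into a left and a right half. In Section 2 we show that, for suitable cycle lengths of $\gamma_1\gamma_2$, a random right half allows us to twist one prescribed cylinder across the cut. In Section 3 we combine such twists so that the right half is restored while the left half undergoes an arbitrary small change preserving its lifting invariant. Section 4 chains these changes together. Section 5 moves a general cover to one with the suitable cycle lengths, and Section 6 concludes.

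The strategy of passing to Dehn twists of larger and larger order comes from \cite{BGS}. Twisting cylinders separately when their circumferences are coprime is familiar from square-tiled surfaces \cite{HL}. The handle slides of Section 3 are those of the classification of surfaces.

Throughout, $d$ is large, and $\eta$ and $C$ denote positive absolute constants that may change between occurrences. A probability is \emph{negligible} if it is at most $\exp(-\eta\log^2d)$.

\section{Chord diagrams}

Fix $\xi=(\xi_1,\ldots,\xi_4)\in\tS_d^4$ with $\xi_1\xi_2$ and $\xi_3\xi_4$ even. A \emph{framed cover} is a tuple $(f_1,\ldots,f_4)\in S_d^4$, modulo simultaneous left multiplication, such that the elements $\tg_i=f_i\xi_if_i^{-1}$ have product $\pm1$. Let $F(\xi)$ be the set of those with product $1$ that can be represented with all $f_i$ even. Dropping a tilde means projecting to $S_d$. Put
$$a=\gamma_1\gamma_2,\qquad b=\gamma_2\gamma_3 .$$
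A \emph{horizontal twist} multiplies $f_3,f_4$ on the left by a power of $a$. A \emph{vertical twist} multiplies $f_2,f_3$ by a power of $b^2$. They act on $(\gamma_i)$ by pure braids and preserve $F(\xi)$. Framed covers related by a sequence of twists are \emph{equivalent}.

Draw each cycle of $a$ as an oriented circle, called a \emph{face}. Its points are \emph{tails}, and between consecutive tails we mark a \emph{head}. Lengths are measured in steps of $a$. The \emph{left chord} $e$ joins the tail $t_e=e$ to the head $h_e$ that follows $\gamma_2^{-1}(e)$, i.e.\ precedes $\gamma_1(e)$. The \emph{right chord} $e$ joins the tail $e$ to the head that follows $\gamma_3(e)$. So a cover consists of the faces and two matchings $u,v$ from heads to tails, and $b=uv^{-1}$. A horizontal twist rotates $v$ relative to $u$.

The \emph{left diagram} is $L=f_1^{-1}f_2$, and the \emph{right diagram} is $R=f_4^{-1}f_3$. A left chord $e$ has two halves $e^-=f_1^{-1}(e)$ and $e^+=f_2^{-1}(e)$, and $L$ records how the halves are glued. It determines the faces and the left matching. When discussing $L$ alone we take $f_1=1$, so that $\ta=\xi_1L\xi_2L^{-1}$.

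To \emph{reglue} $L$ by a permutation $\tau$ of its chords is to glue $e^+$ to $(\tau e)^-$. This gives
\begin{equation}
\label{reglue}
\ta\ \longmapsto\ (\tg_1\tilde\tau\tg_1^{-1})\,\ta\,\tilde\tau^{-1}.
\end{equation}
Geometrically, the faces are cut at the ends of the moved chords. The arc arriving at $t_{\tau e}$ is continued by the arc leaving $t_e$, and the arc arriving at $h_e$ by the arc leaving $h_{\tau e}$. The other chords stay attached to their arcs. A vertical twist by $\tau$ reglues both diagrams by $\tau$.

Let $M$ be the least integer with $M\geq\log^{13}d$ and $M\equiv d+1 \pmod 2$, and put $N=d/(100M+\frac12)$. By the prime number theorem with its classical error term, we can choose distinct primes $\ell_1,\ldots,\ell_M\in[N,N+N/M^2]$. Let $I\subset\{1,\ldots,M\}$ with $|I|\equiv M\pmod2$. A diagram has \emph{shape} $I$ if it has a \emph{small} face $C_i$ of length $\ell_i$ for each $i\in I$ and exactly one further face $D$. The shape $\{1,\ldots,M\}$ is \emph{standard}.

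The face lengths of a shape are odd and pairwise coprime, since the length of $D$ divided by $\ell_i$ is $100M+\frac12-|I|+O(1/M)$. Hence horizontal twists rotate the faces independently. For diagrams $L,R$ of the same shape, all framed covers with these diagrams thus lie in one equivalence class $[L,R]$. Proportions of right diagrams will always refer to the uniform measure on the matchings $v$.

Put $n=\lceil d^{0.99}\rceil$. A \emph{run} is a sequence of $n$ consecutive tails, or of $n$ consecutive heads, on a face. Fix a family $\mathcal S$ of $d^{O(1)}$ subsets of $\{1,\ldots,n\}^2$, each of size at least $n^2/\log^3d$. It consists of the congruence classes modulo 4 and the sets in the proof of Lemma~\ref{realize}. A matching is \emph{rich} if the following conditions hold.

\noindent (R1) Let $k\leq8$, let $X_1,\ldots,X_k$ be distinct runs, and let $Y_j$ be a run of the kind opposite to $X_j$. There are $(1\pm d^{-1/4})n(n/d)^k$ indices $i$ such that, for all $j$, the chord at the $i$-th point of $X_j$ ends in $Y_j$.

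\noindent (R2) For any run of tails, run of heads and $S\in\mathcal S$, some chord joins the two runs at a pair of positions belonging to $S$.

\begin{lemma}
\label{rich}
On any set of faces of total length $d$, a uniform matching is rich with probability at least $1-\exp(-d^{0.3})$.
\end{lemma}

\begin{proof}
There are $d^{O(1)}$ conditions. The count in (R1) has mean $(1+O(d^{-0.9}))n(n/d)^k$, where $n(n/d)^k\geq d^{0.91}$. It changes by $O(1)$ under a transposition, so Azuma's inequality applies. If $S$ has density $\delta$, it has $\delta n/2$ rows with at least $\delta n/2$ entries. Expose the chords at $\delta n/4$ of these rows in turn. Each lands in $S$ with conditional probability at least $\delta n/4d$.
\end{proof}

A diagram is \emph{nearly rich} if it arises from a rich one by regluing $(\log d)^{O(1)}$ chords. An arc is \emph{long} if its length is at least $d/(\log d)^{O(1)}$. The exponents that occur will be absolute constants. In a nearly rich diagram, all but a proportion $d^{-0.01+o(1)}$ of a long arc is covered by uncut runs. So we may use (R1), with this relative error, and (R2) on long arcs.

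For a partition $\lambda$ of $m$, define its \emph{level} $\lev\lambda=m-\max(\lambda_1,\lambda_1')$. If $z\in S_m$ moves $s$ points and $m>4$, Roichman's bound \cite{R} gives
\begin{equation}
\label{roichman}
|\chi_\lambda(z)|/\chi_\lambda(1)\leq\exp(-\eta s\lev\lambda/m).
\end{equation}
Let $\nu_\ell$ be the number of $\ell$-cycles of a permutation. For distinct lengths $\ell$ with sum $s$, the function $\prod\nu_\ell$ on $S_m$ has Frobenius characteristic $h_{m-s}\prod(p_\ell/\ell)$. By the Murnaghan--Nakayama rule, it involves only partitions obtained from the row $(m-s)$ by adding rim hooks of these lengths.

Choose primes $p_1\in[\log^4d,2\log^4d]$ and $p_2\in[\log^{12}d,2\log^{12}d]$ such that the residue of $d$ modulo $p_i$ is at least $\sqrt{p_i}$. They exist because $d(d-1)\cdots(d-k)$ has $O(k\log d)$ prime factors.

Let $p\in\{p_1,p_2\}$ and consider a shape with $|I|\geq M-2p_1$. A \emph{route} is a cyclic sequence $e_1,\ldots,e_p$ of left chords that meets $D$ and has the following properties. At most three \emph{special} faces, including $D$, carry at most eight of its ends in total. Every other face carries at most one end. The points $t_{e_i}$ and $h_{e_{i+1}}$ are never both on special faces.

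\begin{lemma}
\label{route}
Let $u,u'$ be nearly rich left matchings on the same faces that share a route. For all but a proportion $\exp(-\eta\sqrt p)$ of the matchings $v$, one can rotate $v$ so that $\tau=(e_1\ldots e_p)$ is a cycle of $uv^{-1}$ and no other cycle has length divisible by $p$. The same holds for $u'$, with a rotation that differs only on faces missed by the route. In particular, every power of $\tau$ is then a vertical twist.
\end{lemma}

\begin{proof}
Let $Z$ be the group of rotations of the faces met by the route. Say that $z\in Z$ \emph{closes} the route if the rotated $v$ joins $t_{e_i}$ to $h_{e_{i+1}}$ for all $i$. A fixed $z$ does so with probability at most $2d^{-p}$.

If $v$ is rich, at least $|Z|/2d^{p+3}$ elements close the route. Indeed, (R1) gives a rotation of the special faces that sends the right chords at the special ends to the required faces, and this fixes the rotation of those faces. Each remaining link involves two faces $C_i,C_j$ of its own and can be made in $(1+o(1/p))\ell_i\ell_j/d$ ways.

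Fix $z$ and condition on its closing the route. Then $v$ is uniform on the remaining $m=d-p$ heads and tails. Let $\phi=\sum_{p|\ell}\nu_\ell$, a function on $S_m$. Let $X$ be the average of $\phi(u_\zeta v^{-1})$ over all rotations $\zeta$ of the missed faces, where $u_\zeta=\zeta^{-1}u\zeta$. If $X<1$, some $\zeta$ has the desired property. We have $\EE X\leq(1+\log d)/p<\frac12$ and
$$\operatorname{Var}X=\sum_{\lambda\neq(m)}\langle\phi,\chi_\lambda\rangle^2\
\EE_{\zeta,\zeta'}\frac{\chi_\lambda(u_\zeta u_{\zeta'}^{-1})}{\chi_\lambda(1)},\qquad
\sum_\lambda\langle\phi,\chi_\lambda\rangle^2\leq d^2 .$$
A partition $\lambda\neq(m)$ occurring in $\nu_\ell$ has level at least $\min(\ell,m-\ell-1)$. For $p|\ell$ this is at least $\sqrt p-1$.

The route misses at least $M/2$ faces. Except with probability $2^MN^{-M/4}$, the rotations $\zeta,\zeta'$ differ on at least $M/4$ of them. The permutation $u_\zeta u_{\zeta'}^{-1}$ moves every tail on $D$ whose chord ends on such a face, so it moves at least $MN/8\geq d/1000$ points. By \eqref{roichman} and Chebyshev's inequality, $X\geq1$ has probability at most $\exp(-\eta\sqrt p)$. The same is true for $u'$.

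So the expected number of $z$ that close the route but fail for $u$ or $u'$ is at most $4|Z|d^{-p}\exp(-\eta\sqrt p)$. Markov's inequality and Lemma~\ref{rich} finish the proof, since $\sqrt p\geq\log^2d$.
\end{proof}

\section{Exchanges}

Three left chords $x,w,y$ are \emph{parallel} if there are disjoint arcs $P$, from $t_x$ through $t_w$ to $t_y$, and $Q$, from $h_y$ through $h_w$ to $h_x$. The two subarcs between $x$ and $w$ form a \emph{band} $\beta_1$. Its \emph{size} $(s_1,s_1')$ lists their lengths in $P$ and $Q$. Likewise $w$ and $y$ bound a band $\beta_2$ of size $(s_2,s_2')$. Regluing by $x\mapsto y\mapsto w\mapsto x$ turns $\beta_1\beta_2$ into $\beta_2\beta_1$ and preserves the face lengths. We call it an \emph{exchange}, and call it \emph{odd} or \emph{even} according to the parity of $s_1s_2+s_1's_2'$. An exchange on $D$ \emph{has room} if one of the two arcs of $D\setminus(P\cup Q)$ is long.

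Suppose that two disjoint arcs of $D$ contain $t_x,t_z,t_y,t_w$ and $h_w,h_y,h_z,h_x$, in these orders. Regluing by $(x\,y)(z\,w)$ reverses the order of three consecutive bands, so it is a product of two exchanges. We call it a \emph{parallel quadruple}. If the positions of $h_x$ and $h_y$ are interchanged, we call it a \emph{crossed quadruple}.

If $a$ has $k$ cycles, then $\ta$ is, up to sign, a product of $d-k$ independent vectors that span $\operatorname{im}(a-1)\subset\mathbb R^d$. Its top degree part defines an orientation $\omega(L)$ of this space. The space itself is the same for diagrams of one shape that have the same small faces.

\begin{lemma}
\label{invariants}
(1) An exchange preserves $\omega$ and conjugates $a$ by a permutation whose parity is that of the exchange.

\noindent (2) A crossed quadruple reverses $\omega$.

\noindent (3) For two diagrams of one shape with the same small faces, the elements $\ta$ are $A_d$-conjugate if and only if the permutations $a$ are $A_d$-conjugate and the orientations $\omega$ agree.
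\end{lemma}

\begin{proof}
(1) Reglue by $(x\,y)$ to get a diagram $L_0$. The arcs $P,Q$ close up to faces, joined by $w$ and by $\bar w=y^-x^+$. Put $\bar x=x^-y^+$. The diagrams before and after the exchange arise from $L_0$ by $(\bar x\,\bar w)$ and by $(\bar x\,w)$. Both insert $P$ and $Q$ at the ends of $\bar x$. So their permutations $a$ are conjugate by the rotations of $P$ and $Q$ through $\pm s_1$ and $\pm s_1'$, which have the stated total parity.

By \eqref{reglue}, the two orientations are, up to a common sign,
$$[\gamma_1\bar x,\gamma_1e]\wedge\omega(L_0)\wedge[\bar x,e]\qquad\mbox{for } e=\bar w,\,w.$$
They agree, because $w,\bar w$ lie on one face of $L_0$ and so do $\gamma_1w,\gamma_1\bar w$.

(2) For $\tau=(x\,y)(z\,w)$, formula \eqref{reglue} reads
$$[\gamma_1x,\gamma_1y][\gamma_1z,\gamma_1w]\,\ta\,([xy][zw])^{-1}.$$
This depends only on $\ta$ and the positions of the eight ends. In the parallel position it preserves $\omega$ by (1), and interchanging $h_x,h_y$ changes its sign.

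(3) Suppose $a'=\rho a\rho^{-1}$ with $\rho$ even. Then $\rho$ preserves each face, so it has determinant one on $\operatorname{im}(a-1)$. The sign in $\ta'=\pm\rho\ta\rho^{-1}$ is therefore read off from $\omega$.
\end{proof}

The next lemma realizes exchanges by twists that leave the right diagram unchanged.

\begin{lemma}
\label{realize}
Let $L$ be nearly rich, of shape $I$ with $|I|\geq M-2p_1$. Let $L'$ arise from $L$ by $(\log d)^{O(1)}$ exchanges on $D$ that have room, an even number of them odd. Then $[L,R]=[L',R]$ for all but a proportion $\exp(-\eta\sqrt{p_2})$ of the $R$.
\end{lemma}

\begin{proof}
Using (R2), choose a \emph{spare} parallel triple with its tails on one small face and its heads on another. We require its $s_1$ to be odd and its arcs $P,Q$ to have lengths $2q,q'$, with primes $q\in[n,3n/2]$ and $q'\in[2n,3n]$. Its exchange is odd. Whenever we perform an odd exchange on $D$, we will at the same time perform or undo the spare exchange. At the end the spare triple is back in its original state.

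Consider an exchange of $x,w,y$ on $D$, together with the spare one if it is odd. Let $s,s'$ be the lengths of $P,Q$. Identify the faces before and after the move by the identity outside the exchanged bands. Choose a route of length $p_2$ with $e_1=x$ and $e_3=y$, and with the outer spare chords as $e_5,e_7$ if needed. Its other chords join distinct small faces away from the spare triple. The two left matchings share this route.

Apply Lemma~\ref{route}, and twist both covers by $\tau^2$. Since $\tau^2x=y$, the arcs $P,Q$ close up to faces, and likewise for the spare triple. The rest of the faces met by the route merge into a single face, whose length we call $s''$. The two resulting covers have the same left diagram, as in the proof of Lemma~\ref{invariants}, and the same right diagram. They differ by a rotation of the faces. It is through $\pm s_1$ on $P$, through $\pm s_1'$ on $Q$, similarly on the two spare faces, and trivial on the merged face. On the missed faces it is uncontrolled.

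By the Chinese remainder theorem this rotation is a horizontal twist, provided that:

\noindent (a) no odd prime divides two of the face lengths;

\noindent (b) either all lengths are odd, or exactly two are even, one of these two is $2$ modulo $4$, and their rotations have the same parity.

To arrange (a) and (b), we use the room. Say it lies beyond $y$, the other case being symmetric. Choose there a fourth parallel chord, which cuts off a band $\beta_3$ of size $(s_3,s_3')$. Factor the given exchange as
$$\beta_1(\beta_2\beta_3)\ \longrightarrow\ \beta_2(\beta_3\beta_1)\ \longrightarrow\ \beta_2\beta_1\beta_3 .$$
The parities of the two steps add up to that of the given exchange. In both steps the rotations are $\pm s_1,\pm s_1'$. The pair $(s,s')$ is the size of $\beta_1\beta_2\beta_3$ in the first step and of $\beta_3\beta_1$ in the second.

If $s_2$, $s_2'$ and $s_1+s_1'$ are all odd, take $s_3,s_3'$ even. Otherwise take $s_1+s_3$ and $s_1'+s_3'$ odd. In each coordinate at most one of the two steps then has an even length, and we make it $2$ modulo $4$. Moreover, if $s$ and $s'$ are both even in some step, then $s_1\equiv s_1'\pmod2$ and the step is even. The number of faces of even length is always even. An odd step therefore has exactly two even faces, namely one of $P,Q$ and the face of length $2q$, and both rotations are odd. An even step has no even face, or has $P,Q$ even with rotations of equal parity, or has one of $P,Q$ and the merged face even with even rotations. So (b) holds for $(s_3,s_3')$ in a suitable class modulo $4$.

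Now fix the faces to be used by the two routes. In each step this fixes $E=s+s'+s''$. Condition (a) asks that $(s,s')$ avoid $(0,0)$, $(0,E)$ and $(E,0)$ modulo every odd prime, and that $ss's''$ be prime to $q,q'$ and the $\ell_i$. Let $(s_3,s_3')$ range over an $n\times n$ box. The last requirement removes $O(Mn)$ points. The first removes at most six classes modulo each odd prime $\ell\leq d$. Since $\prod_{\ell\geq3}(1-6/\ell^2)>0$ and
$$\sum_{Y<\ell\leq d}6(n/\ell+1)^2=O(n^2/Y+d),$$
taking for $Y$ a large constant shows that a positive proportion of our class modulo 4 survives. The surviving set depends on $O(1)$ integers of size $O(d)$, and we include all such sets in $\mathcal S$. So (R2) supplies the fourth chord. Summing the exceptional proportions over all steps proves the lemma.
\end{proof}

We now show that exchanges generate all small changes of the large face.

\begin{lemma}
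\label{generate}
Let $L,L'$ be nearly rich diagrams of the same shape with $\omega(L)=\omega(L')$. Suppose that they differ by an even regluing $\sigma$ of $k=(\log d)^{O(1)}$ chords, all of whose ends lie on $D$. Then they are related by $O(k)$ exchanges on $D$ that have room.
\end{lemma}

\begin{proof}
Let $\Gamma\subset D$ be a long arc containing none of the $2k$ ends. We will use $O(k)$ \emph{auxiliary} chords with both ends in $\Gamma$, and only the relative order of these ends will matter. So we may first carry out the construction as if any two points of $\Gamma$ were joined by a chord. Afterwards (R1) provides actual chords in the same order, with long arcs between their ends.

Call a chord \emph{free} if both of its halves come from auxiliary chords. New auxiliary ends can be placed on either side of an end of a free chord. In each exchange below, one of the two complementary arcs begins with a piece of $\Gamma$, so there is room.

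\emph{Step 1. A regluing by a 3-cycle of free chords that keeps $D$ a single face is a product of $O(1)$ exchanges, if two heads or two tails are consecutive among its six ends.}

By symmetry, say that $h_1$ is directly followed by $h_2$. Since no arc closes up, the 3-cycle is $1\mapsto2\mapsto3\mapsto1$ and the tails are in the cyclic order $t_3,t_2,t_1$. On the heads, its effect is to cut out $[h_1,h_2]$ and insert it at $h_3$. It is an exchange when the order of the ends is $t_3,t_2,t_1,h_1,h_2,h_3$.

Take auxiliary chords $x,w,y$ such that $t_x,t_w$ closely enclose either $[h_1,h_2]$ or $h_3$. Let $t_y$ be a target point outside $[t_x,t_w]$ and $[h_1,h_2]$. Put $h_y,h_w,h_x$ just before $t_x$. These chords are parallel both before and after the 3-cycle. Their exchange commutes with the 3-cycle and carries the enclosed heads to the target. Conjugating by two such exchanges produces the required order.

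\emph{Step 2. Reduction to disjoint transpositions of free chords.}

Let $x,y$ be auxiliary chords with $t_x,t_y$ consecutive and $h_y,h_x$ consecutive, so that they bound a band. To \emph{move the band into} a chord $e$ is to replace $x,y,e$ by $x^-y^+$, $e^-x^+$, $y^-e^+$. If $e$ is free, Step 1 applies. For arbitrary $e$, first move the band into a new auxiliary chord $e'$ that does not cross $e$. We orient $e'$ so that the cyclic order is $t_{e'},t_e,h_e,h_{e'}$ or $t_e,t_{e'},h_{e'},h_e$. One exchange then moves the band into $e$ and restores $e'$.

Write $\sigma=\iota\iota'$ with $\iota^2=\iota'^2=1$. Choose disjoint bands $U_e,V_e,W_e$ for each of the $k$ chords $e$. Move them into the chords of $L$ and of $L'$, respectively, so as to form the chains
$$e^-\,U_e\,V_e\,W_e\,e^+\qquad\mbox{and}\qquad(\sigma e)^-\,U_{\sigma e}\,V_{\iota'e}\,W_e\,e^+ .$$
The resulting diagrams $L_1,L_1'$ differ by $\iota$ on the chords between the $U$'s and $V$'s, and by $\iota'$ on those between the $V$'s and $W$'s. This is an even number of disjoint transpositions of free chords.

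\emph{Step 3. Handle slides.}

A transposition $(e\,e')$ performs two surgeries on the face $D$ of $L_1$, at the ordered pairs $(t_e,t_{e'})$ and $(h_e,h_{e'})$. Call these pairs \emph{handles} and their points \emph{feet}. Surgery along all the handles gives one circle. So omitting a handle $H$ gives two circles, each carrying a foot of $H$.

We may slide a foot of $H$ along its circle to any point of $\Gamma$. To do so, replace its chord $e'$ by a new auxiliary chord, with one end at the new place and the other end next to the other end of $e'$. The reglued diagram changes by a 3-cycle as in Step 1.

Call two handles a \emph{block} if their four feet are consecutive and alternate. A block does not affect the circles formed by the other handles. Suppose that $H$ is not yet in a block. Undoing the other surgeries joins the two circles of $H$, so some handle $H'$ outside the blocks meets both circles. The two sides of a foot of $H'$ then lie on different circles, and we slide the feet of $H$ there. Now $H$ encloses just this foot. We can therefore slide the other foot of $H'$ next to it, forming a block. Repeating this, we arrange all handles into blocks.

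The same slides, with the roles of $H$ and $H'$ alternating, carry a block to any place and rotate its feet cyclically. So only the cyclic order of its feet matters. Write $\langle H,H'\rangle$ if the first foot of $H'$ directly follows the first foot of $H$, and write $\bar H$ for $H$ reversed. Then $\langle H,H'\rangle=\langle H',\bar H\rangle$.

Take two blocks $\langle H_1,H_2\rangle$ and $\langle H_3,H_4\rangle$. Surgery along $H_2$ and $H_4$ cuts two little circles $O_2,O_4$ off a main circle $O$. The handle $H_1$ runs from $O$ to $O_2$, and $H_3$ runs from $O$ to $O_4$. Slide the first foot of $H_1$ to $O_4$, then the second foot of $H_3$ to $O_2$, then the second foot of $H_1$ to $O$. This gives
$$\langle H_1,H_2\rangle\langle H_3,H_4\rangle\ \longrightarrow\ \langle H_3,H_2\rangle\langle\bar H_1,H_4\rangle .$$
Hence we can pair the handles into blocks as we please. Applying the move twice reverses one handle in each of two blocks.

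Group the transpositions in pairs. For each pair, let the two tail handles form a block and the two head handles form a block. After reversals every pair is a parallel quadruple, except that the last one may be crossed. By Lemma~\ref{invariants} a crossed quadruple would give $\omega(L')=-\omega(L)$. So all the quadruples are parallel, and each is a product of two exchanges.
\end{proof}

Fix once and for all an $A_d$-class $\cA\subset\tA_d$ of standard shape. A left diagram is \emph{admissible} if $L\in A_d$ and $\ta\in\cA$. Two nearly rich admissible diagrams are \emph{adjacent} if they differ in at most $M$ chords, whose ends meet at most three small faces.

\begin{corollary}
\label{adjacent}
If $L,L'$ are adjacent, then $[L,R]=[L',R]$ for all but a negligible proportion of the $R$.
\end{corollary}

\begin{proof}
We first merge the affected small faces into $D$. By (R1), $L$ has a route of length $p_1$ of the following kind. Its only ends on $D$ are $t_{e_1}$ and the head directly after it, which is $h_{e_3}$. Its other ends lie on prescribed distinct small faces, including the affected ones. The diagram $L'$ has such a route through the same faces. Identify the faces of $L$ and $L'$ so that the routes coincide.

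Outside the exceptional set of Lemma~\ref{route}, twisting by $\tau$ gives $[L,R]=[L_1,R_1]$ and $[L',R]=[L_1',R_1]$ with the same $R_1$. The new shape has $M-2p_1+2$ small faces. The diagrams $L_1,L_1'$ do not depend on $R$, and they differ by an even regluing on the new face $D$. Since twists preserve $F(\xi)$ and $R_1$ is common to both, their elements $\ta$ are $A_d$-conjugate.

By Lemmas~\ref{invariants} and \ref{generate}, $L_1$ and $L_1'$ are related by exchanges with room. An even number of these are odd, because the centralizer of $a$ lies in $A_d$. So Lemma~\ref{realize} applies, unless $R_1$ is exceptional for it. There are at most $d^{2p_1}$ rotations that may have closed the route, and for each of them the passage from the old right matching to the new one is injective. Hence $R_1$ is exceptional for a proportion at most $d^{2p_1}\exp(-\eta\sqrt{p_2})$ of the $R$, which is negligible.
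\end{proof}

\section{Standard covers}

Fix the parities of the $\gamma_i$, with $a$ even. Define a probability measure $\mu$ as follows. Choose $(\tg_1,\ldots,\tg_4)$ uniformly with these parities and product one. Choose $f_i\in A_d$ uniformly and independently, and put $\xi_i=f_i^{-1}\tg_if_i$. Given $\xi$, the framed cover is uniform in $F(\xi)$.

In this section we condition on $\ta\in\cA$. Then $(\xi_1,\xi_2,L)$ and $(\xi_3,\xi_4,R)$ are independent, and each of $u,v$ is uniform among the matchings of one parity. Given $\xi_1,\xi_2$, the diagram $L$ is uniform among the admissible ones.

\begin{lemma}
\label{chain}
Let $L,L'$ be two such diagrams, independent given $\xi_1,\xi_2$. Except with negligible probability, they are joined by a chain of at most $d^2$ successively adjacent diagrams.
\end{lemma}

\begin{proof}
We need three operations on nearly rich diagrams.

\emph{Correction.} A diagram of standard shape can be made admissible by regluing $O(1)$ chords on $D$. A transposition with ends in the order $t_x,h_x,t_y,h_y$ changes the parity of $L$ and keeps the shape. An odd exchange and a crossed quadruple then adjust the class of $\ta$, by Lemma~\ref{invariants}.

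\emph{Windows.} Put $M'=\lfloor M/2\rfloor$. A \emph{base} is a nearly rich diagram of shape $\emptyset$ if $M$ is even, and of shape $\{M\}$ if $M$ is odd. For $i\leq M'$, an $i$-th \emph{window} consists of three chords $x,w,y$ on $D$. Their tails follow each other at distances $\ell_{2i-1}$ and $\ell_{2i}$. Their heads lie, in the same cyclic order, in a disjoint arc of length at most $N$. Regluing by $x\mapsto w\mapsto y\mapsto x$ cuts off two faces of lengths $\ell_{2i-1},\ell_{2i}$. A \emph{windowing} is a choice of one window for each $i$, on pairwise disjoint arcs. It turns a base into a diagram of standard shape.

By (R1), any arc of $D$ of length $10N$ contains an $i$-th window. Such an arc remains available after removing the arcs of three windowings and $o(M)$ further arcs of length at most $2N$. Hence two windowings of a base can be joined, through a third one disjoint from both, by changing one window at a time. Also, two bases that differ in $o(M)$ chords have a common windowing avoiding these chords. After correction, each of these steps gives a pair of adjacent diagrams.

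\emph{Repair.} A diagram with $k\leq M$ faces becomes a base after $O(k)$ transpositions. Let $D$ be its longest face. For each face shorter than $d/M^3$, transpose a chord $x$ ending on it with a chord $y$ having both ends on $D$. One of the two surgeries merges the short face into $D$. The other merges a further face into $D$ or splits $D$. In the latter case we place $y$ so that the new face has length between $d/M^3$ and $5d/M^3$. Now all faces are long. Merge them into $D$ two at a time, transposing a chord between them with a chord on $D$. If $M$ is odd, one extra face remains. We replace it by $C_M$, transposing two chords whose tails lie on $D$ at distance $\ell_M$, with one head on the extra face and the other on the rest of $D$.

We may assume that $L$ is rich. We express it as a windowing of a random base $\Lambda$. For each $i\leq M'$, choose a chord on $D$ whose ends are at distance at least $2N$ from each other and from those chosen earlier. Choose chords from $C_{2i-1}$ and $C_{2i}$ whose heads follow its head within distance $N$, in the appropriate order, and reglue by the inverse of a window. By (R1) there are at least $(\eta N^4/d)^{M'}$ choices in all, and we pick one uniformly. Again by (R1), a base has at most $(CN^2/d)^{M'}$ windowings. The density of $(\xi_1,\xi_2,L)$ with respect to the uniform measure on $\tS_d^2\times S_d$ is at most $Cd^2N^{2M'}$. So the density of $(\xi_1,\xi_2,\Lambda)$ is at most $C^M$.

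Let $\sigma_1=1$ and $\sigma_t=\sigma_{t-1}(t\ j_t)$, with $j_t$ uniform in $\{1,\ldots,t\}$ and independent of everything else. Each $\Lambda\sigma_t$ also has density at most $C^M$. A uniform permutation has at least $k$ cycles with probability at most $(3\log d/k)^k$. Take $k=M/\sqrt{\log\log d}$ and use Lemma~\ref{rich}. Except with negligible probability, all the $\Lambda\sigma_t$ are rich and have $o(M)$ faces. Repairing them gives a sequence of bases in which neighbors differ in $o(M)$ chords.

Do the same for $L'$. Since $\sigma_d$ is uniform in $S_d$, the two sequences can be coupled so as to end at the same base. Windows and corrections now give a chain of length $O(dM)$ from $L$ to $L'$.
\end{proof}

\begin{theorem}
\label{standard}
There is an assignment of an equivalence class $\OO(\xi)\subset F(\xi)$ of connected covers, or of the empty set, to each $\xi$ with the following property. Conditionally on $\ta\in\cA$, the probability that the framed cover lies outside $\OO(\xi)$ is negligible.
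\end{theorem}

\begin{proof}
Take two covers, independent given $\xi$, with diagrams $L,R$ and $L',R'$. The chain of Lemma~\ref{chain} is independent of $R$. Applying Corollary~\ref{adjacent} to each link, we get $[L,R]=[L',R]$ except with negligible probability. By symmetry the same holds for $[L',R]=[L',R']$. A cover with a rich left diagram of standard shape is connected. So we can take for $\OO(\xi)$ the class of connected covers with the largest conditional probability, if there is one.
\end{proof}

\section{Random twists}

We now remove the condition $\ta\in\cA$. Let $B$ be the event that the framed cover lies outside $\OO(\xi)$. It is invariant under twists. Put $J=\lceil d^{0.1}\rceil$ and $K=\lceil d^{0.002}\rceil$, and call a cycle \emph{short} if its length is at most $K$. A cover is \emph{generic} if it satisfies the following conditions.

\noindent (G1) The cycle lengths of $b$ that exceed $d^{0.999}$ have least common multiple at least $\exp(10^{-4}\log^2d)$.

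\noindent (G2) For no $e$ do both $e$ and $\gamma_2(e)$ lie on cycles of $b$ of length at most $2J$.

\begin{lemma}
\label{short}
Let $a_j=\gamma_1b^{2j}\gamma_2b^{-2j}$. The $\mu$-probability that (G2) holds and each of $a_1,\ldots,a_J$ has a short cycle is negligible.
\end{lemma}

\begin{proof}
Draw the chord diagram of $(\gamma_2,\gamma_3,\gamma_4,\gamma_1)$, whose faces are the cycles of $b$, and fix $b$. At the cost of a factor 4, the two matchings $u,v$ are uniform and independent. The cycles of $a_j$ are the alternating cycles formed by $u$ and by $v$ rotated through $2j$ steps. Condition (G2) says that every chord of $u$ has an end on a face longer than $2J$.

Fix such an end and expose its $u$-chord. For each $j$, follow the alternating path from it for $2K$ steps, exposing chords as we go. These paths enter $v$ at $J$ distinct starting points. Stop a path when it calls for a chord that is already exposed, or for the $v$-chord at another starting point. A path that closes up is stopped, and each exposure causes a stop with conditional probability $O(JK/d)$. So more than $\sqrt J$ paths close up with probability at most $(CJ^2K^2/d)^{\sqrt J}$. We may thus assume that each chord of $u$ lies on a short cycle for at most $\sqrt J$ values of $j$.

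We use Talagrand's inequality \cite[Theorem 5.1]{T}. Let $U,V$ be sets of permutations. Suppose that each $u\in V$ admits weights $\alpha_e\geq0$ with $\sum\alpha_e^2\leq1$, such that every $u'\in U$ differs from $u$ on a set of weight at least $t$. Then $\Pr(U)\Pr(V)\leq\exp(-t^2/16)$.

Fix $v$. Each $a_j$ has the cycle type of a uniform permutation, so it has no short cycle with probability at least $2\eta/K$. Let $U$ be the set of $u$ for which this happens for at least $\eta J/K$ values of $j$. Then $\Pr(U)\geq\eta/K$. Suppose now that $u$ has a short cycle for every $j$. Choose one for each $j$, and weight a chord by the number of chosen cycles through it. The squares of the weights sum to at most $J^{3/2}K$. Every $u'\in U$ differs from $u$ on a set of weight at least $\eta J/K$. So these $u$ have probability at most $CK\exp(-\eta\sqrt J/K^3)$.
\end{proof}

\begin{theorem}
\label{generic}
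The $\mu$-probability that a cover is generic and lies in $B$ is negligible.
\end{theorem}

\begin{proof}
Let $\psi\geq0$ be a class function with $\EE\psi(b)\leq1$, and let $f$ be an $A_d$-invariant function on $\tS_d$. We claim that
\begin{equation}
\label{transfer}
\big|\EE[1_B\,\psi(b)f(\ta)]\big|^2\leq4\|f\|^2\max_{b,\chi}\ \EE_{z\in\langle b^2\rangle}\frac{|\chi(\tilde z)|}{\chi(1)} .
\end{equation}
Here $b$ ranges over the support of $\psi$, and $\chi$ ranges over the irreducible characters whose isotypic component $f_\chi$ is nonzero. The norm is that of $L^2$ for the uniform probability measure.

Indeed, $B$ is invariant, so we may replace $f(\ta)$ by $X=\EE_zf(\tg_1z\tg_2z^{-1})$. Given $b$, the elements $\tg_1,\tg_2$ are independent and uniform in their cosets. At the cost of a factor 4, let them range over $\tS_d$. Then
$$\EE|X|^2=\EE_z\,\EE\big[\overline{f(\ta)}\,f(\ta\cdot\tg_2^{-1}\tilde z\tg_2\cdot\tilde z^{-1})\big].$$
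The average of $\tg_2^{-1}\tilde z\tg_2$ acts on each isotypic component as the scalar $\chi(\tilde z)/\chi(1)$, and \eqref{transfer} follows from Cauchy--Schwarz. Horizontal twists give the same inequality with the roles of $a$ and $b$ interchanged and $z\in\langle a\rangle$.

We will apply \eqref{transfer} only when every $\chi$ has level greater than $K$ or is a spin character, i.e.\ is nontrivial on $-1$. Spin representations of $\tA_\ell$ have dimension at least $2^{\ell/2-2}$ \cite{S}, and character values at a lifted $\ell$-cycle are at most $\sqrt{2\ell}$. So if $z$ is even and has a cycle of odd length $\ell$, restriction to $\tA_\ell$ bounds every spin character ratio at $\tilde z$ by $\sqrt{2\ell}\,2^{2-\ell/2}$. Together with \eqref{roichman}, this gives two estimates for the maximum in \eqref{transfer}.

\noindent (i) It is at most $2N^{-m}$ if the twisting element has $m\leq10M$ cycles of distinct prime lengths in $[N,2N]$.

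\noindent (ii) It is negligible if $b$ satisfies (G1) and no spin character occurs.

For $0\leq m\leq10M$, let $\phi_m$ be the multiple of $\sum_S\prod_{\ell\in S}\nu_\ell$ with mean one, where $S$ ranges over the sets of $m$ primes in $[N,2N]$. The sum has mean at least $(4m\log d)^{-m}$ and second moment at most $\prod_\ell(1+4/\ell)=O(1)$. Hence
$$\|\phi_m\|^2\leq\exp(Cm\log\log d).$$
The lengths in $S$ add up to at most $d/5$, so each rim hook lies entirely in the first row or entirely below it. Thus $\phi_m-1$ involves only levels at least $N$. In particular, $\phi_m$ has mean one on each coset of $A_d$.

Let $\theta_m$ be the restriction of $\phi_m$ to the even permutations without short cycles, rescaled to have mean one on $A_d$. Then $\|\theta_m\|\leq Cd\|\phi_m\|$. Let $\theta_*$ be the indicator of $\cA$ with the same normalization, so that $\|\theta_*\|^2\leq d^{M+2}$. If $d-\lambda_1\leq K$, then $\chi_\lambda$ is a polynomial in $\nu_1,\ldots,\nu_K$. So every character of level at most $K$ is constant on the even permutations without short cycles. Hence a difference of two $\theta$'s involves no such character.

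By Lemma~\ref{short} and the invariance of $B$, the probability in question is at most
$$J\,\EE[1_B\,1_{\rm (G1)}(b)\,\theta_0(a)]$$
plus a negligible term. Write $\approx$ for equality up to a negligible error, and put $m_1=\lceil\log d\rceil$. By (ii),
$$\EE[1_B1_{\rm (G1)}\theta_0]\approx\EE[1_B1_{\rm (G1)}\theta_{m_1}]\leq\EE[1_B\theta_{m_1}] .$$
Choose $m_1<\cdots<m_t=10M$ with $m_{i+1}\leq2m_i$. Let $\theta=\theta_m$ and $\theta'$ be consecutive terms of the list $\theta_{m_1},\ldots,\theta_{m_t},\theta_*$. Then
$$\EE[1_B\theta(\ta)]\approx\EE[1_B\phi_m(b)\theta(\ta)]\approx\EE[1_B\phi_m(b)\theta'(\ta)]\approx\EE[1_B\theta'(\ta)] .$$
The outer steps use horizontal twists and $f=\phi_m-1$. There $a$ has at least $m/10$ cycles as in (i). The middle step uses vertical twists and $f=\theta-\theta'$, for which $\|f\|^2\leq N^{m/2}$. In each case the squared error is at most $N^{-m/20}$, which is negligible. Finally, $\EE[1_B\theta_*]$ is negligible by Theorem~\ref{standard}.
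\end{proof}

\section{Main components}

In this section a \emph{class} is an $A_d$-conjugacy class in $\tS_d$. It is \emph{large} if its elements have at most $\log^2d$ cycles.

\begin{lemma}
\label{mixing}
Let $w$ be the density of the product of independent uniform elements of two large classes, with respect to the uniform measure on its coset of $\tA_d$. Then $\|w-1\|^2=O(1/d)$.
\end{lemma}

\begin{proof}
Apply Plancherel's formula on $\tS_d$. The Fourier coefficient of a class commutes with $\tA_d$, so its singular values have multiplicity at least half the dimension. A large class has density at least $\exp(-2\log^3d)$. Hence the representations of dimension at least $e^{\sqrt d}$ contribute $O(e^{-\sqrt d})$ in total. These include the spin representations and those that split over $A_d$.

Each remaining nonlinear character contributes $|\chi(\cC)\chi(\cC')|^2/\chi(1)^2$. By Larsen and Shalev \cite{LaS}, $|\chi(\gamma)|\leq\chi(1)^{1/5+o(1)}$ whenever $\gamma$ has $d^{o(1)}$ cycles of length less than 5. By Liebeck and Shalev \cite{LiS}, $\sum_{\chi(1)>1}\chi(1)^{-1}=O(1/d)$.
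\end{proof}

It follows by Cauchy--Schwarz that independent elements of $r\geq4$ large classes, with even product, have product one with probability $(1+o(1))/d!$. This yields the counts in Example~\ref{total}. For $r=4$ it also follows that conditioning on product one changes the law of two consecutive frames $f_i,f_{i+1}$ by $O(d^{-1/2})$ in total variation.

\begin{lemma}
\label{typical}
A uniform quadruple with product one from four large classes is generic with probability $1-o(1)$.
\end{lemma}

\begin{proof}
We may take $\gamma_2,\gamma_3$ independent in their classes, and $b$ is then nearly uniform in its coset. With probability $1-o(1)$, its order is $\exp((\frac12+o(1))\log^2d)$ by Erd\H{o}s and Tur\'an \cite{ET}. By Chebyshev's inequality, the product of its cycle lengths up to $d^{0.999}$ is $\exp((\frac12(0.999)^2+o(1))\log^2d)$. This gives (G1).

Suppose that (G2) fails. The diagram of $(\gamma_2,\gamma_3)$ then has one or two faces of length at most $2J$ that are met by $j$ chords, of which $k\geq1$ have both ends on them. There are at most $(CJ)^{2+2k}$ choices for the lengths and for the positions of these $k$ chords. Each of the $j+k$ arcs between successive ends links two halves that are consecutive in a cycle of $\xi_2$ or $\xi_3$. So the $2j$ halves form $j-k$ segments and at most $2k$ full cycles. A segment can be placed in at most $d$ ways, and a full cycle in $O(J\log^2d)$ ways. The $j$ gluings occur with probability $O(d^{-j})$. The total probability is therefore at most
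$$\sum_{k\geq1}CJ^2\,(CJ^4\log^4d/d)^k=o(1).\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorems~\ref{every} and \ref{random}]
Choose $\tg_1,\ldots,\tg_r$ independently, and condition on their product being one. For Theorem~\ref{every}, each is uniform in a class with at most $\kappa\log d$ cycles. For Theorem~\ref{random}, each is uniform in a coset of $\tA_d$.

Divide the tuple into four consecutive blocks. After braiding the blocks if necessary, the first two block products have equal parity. The law of the four block products has density at most $C\exp(4\kappa\log^2d)$ with respect to $\mu$. Fix $\kappa$ so small that two negligible events retain probability $o(1)$: the event of Theorem~\ref{generic}, and the event that some block product has more than $\log^2d$ cycles. By Lemma~\ref{typical}, the framed cover formed by the block products then lies in $\OO(\xi)$ with probability $1-o(1)$. Twists of the blocks are pure braids of the $r$-tuple. So the tuple is transitive with probability $1-o(1)$, and the following holds.

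\noindent $(*)$ Conjugate the four blocks by uniform elements of $A_d$, conditioned on the product remaining one. The new tuple has the same law, and with probability $1-o(1)$ it lies in the same component.

We claim, for $3\leq j\leq r-1$, that with probability $1-o(1)$ the component is a function of the classes of $\tg_1,\ldots,\tg_j$ and of the tuple $(\tg_{j+1},\ldots,\tg_r)$ up to $A_d$-conjugacy. For $j=3$ this is $(*)$. To pass from $j$ to $j+1$, apply $(*)$ to the blocks
$$\tg_1\ |\ \tg_2,\ldots,\tg_j\ |\ \tg_{j+1}\ |\ \tg_{j+2},\ldots,\tg_r .$$
By Lemma~\ref{mixing}, the relative conjugation of the last two blocks is nearly uniform. Apply the claim for $j$ to the new tuple. It shows that the component is, with probability $1-o(1)$, a function of the data for $j+1$ and of an independent random variable. Fixing a suitable value of that variable proves the claim.

For $j=r-1$, we conclude that one component contains almost all product-one tuples from the given classes. In the second setting this holds for almost all choices of classes.

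If $G=A_d$, these tuples represent exactly one type. Suppose that some $\gamma_j$ is odd. An odd element has the same conjugates under $A_d$ and $S_d$. For an even $\gamma_i$, the standard pure braid of the $i$-th point around the $j$-th conjugates $\tg_i$ by an odd element and preserves all the other classes. So pure braids permute transitively the choices of $A_d$-classes inside given $S_d$-classes, and the same component serves for all of them.

Counting tuples weights a cover by the inverse order of its automorphism group. A connected cover with a nontrivial automorphism has its monodromy in the centralizer of a fixed point free element of prime order. There are at most $(C^d\sqrt{d!})^{r-1}$ such covers. A type with large classes has at least $(d!)^{r-2}\exp(-Cr\log^3d)$ covers, which is far more for $r\geq4$. So the weights can be ignored.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{slope}]
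For a permutation $\gamma$, let $\Sigma(\gamma)$ be the sum of the reciprocals of its cycle lengths. By \cite[Theorem 1.2]{C}, the component with orbit $\OO$ has slope
$$\frac{12\delta_\OO}{\delta'_\OO+\big(d-\sum_i\Sigma(\gamma_i)\big)|\OO|}.$$
Here $\delta'_\OO$ is the sum, over $\OO$ and over the three degenerations, of $\Sigma$ evaluated at the monodromy of the vanishing cycle. The sum $\delta_\OO$ omits the nodes that stabilization maps to smooth points. After reordering the branch points, each of the three monodromies is of the form $a=\gamma_1\gamma_2$.

On a type, $a$ is within $O(d^{-1/2})$ of uniform in its coset, by Lemma~\ref{mixing}. It has more than $\log^2d$ cycles with negligible probability. This follows from the density bound above for Theorem~\ref{every}, and from Markov's inequality for almost all types in Theorem~\ref{random}. Hence $\Sigma(a)$ has bounded second moment, and its mean tends to $\sum\ell^{-2}=\pi^2/6$.

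A permutation in a large class has at most $\min(\log^{2k}d,2^{\log^2d})$ invariant sets of size $k$. So with probability $1-o(1)$ both $\langle\gamma_1,\gamma_2\rangle$ and $\langle\gamma_3,\gamma_4\rangle$ are transitive, and by Riemann--Hurwitz the degenerate curve has two components of positive genus. No node is then omitted. Since $\OO$ fills almost all of its type, both $\delta_\OO/|\OO|$ and $\delta'_\OO/|\OO|$ tend to $\pi^2/2$. Finally $g=d-O(\log^2d)$, so the slope is $(6\pi^2+o(1))/g$.
\end{proof}

Two questions are not settled by this method. We do not classify the small components, and we do not treat profiles with many cycles, such as the profiles ${\bf c}_\nu$ of \cite[Section 3]{C}. The bound $\kappa\log d$ in Theorem~\ref{every} reflects the first step of Theorem~\ref{generic}, where only $\exp(O(\log^2d))$ twists are available.

\end{document}
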